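\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{definition}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\af}{\mathfrak{a}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Jord}{\operatorname{Jord}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Integrability of the discrete series of $p$-adic groups]
{The Plancherel density and the integrability of the discrete series of $p$-adic groups}
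\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Theorems of Trombi--Varadarajan, Hecht--Schmid and Mili\v{c}i\'c determine the exponents $r<2$ for which a discrete series representation of a real semisimple group has its matrix coefficients in $L^r$. We prove a counterpart of their criterion for every semisimple $p$-adic group. The role of the noncompact roots is taken by maximal Levi subgroups along which the Plancherel density has a pole.

We deduce the exact integrability exponent of all generic discrete series, of all discrete series of split symplectic and odd orthogonal groups, and of all unipotent discrete series of split adjoint groups. For a split almost simple group with Coxeter number $h$, the representations in these classes are $L^r$ for every $r>2-2/h$. Outside type $A$ this bound is optimal.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
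Let $F$ be a finite extension of $\mathbb{Q}_p$, let $G$ be the group of $F$-points of a connected semisimple group, and let $\pi$ be a discrete series representation of $G$. We say that $\pi$ \emph{is $L^r$} if its smooth matrix coefficients belong to $L^r(G)$, and we write $r(\pi)$ for the infimum of such $r>0$. By definition $\pi$ is $L^2$. The problem is to determine how far below $2$ one can go.

For real groups the answer is classical \cite{TV}, \cite{HS}, \cite{Mi}. If $1\le r<2$, the discrete series with Harish-Chandra parameter $\lambda$ has its $K$-finite matrix coefficients in $L^r$ if and only if
\begin{equation}\label{eq:TV}
|\pair{\lambda}{\beta}|>\Big(\frac2r-1\Big)k(\beta),\qquad
k(\beta):=\frac12\sum_{\alpha>0}|\pair{\alpha}{\beta}|,
\end{equation}
for every noncompact root $\beta$. For $p$-adic groups the case $r=1$ was settled by Silberger \cite{Si1}: only the supercuspidal representations are integrable. For $1<r<2$, Casselman's asymptotics reduce the problem to a knowledge of the exponents of the Jacquet modules of $\pi$, which are not available in general. To our knowledge no counterpart of \eqref{eq:TV} has been given (see Section \ref{Sect:known} for the known results).

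The goal of this paper is to give one. Let $(M,\xi)$ be the cuspidal support of $\pi$, and let $\lambda$ be the real part of the central character of $\xi$. For a maximal Levi subgroup $L\supset M$, let $x_L$ span the real Lie algebra of its split center. We shall show in Theorem \ref{thm:main} that $\pi$ is $L^r$ if and only if
\begin{equation}\label{eq:crit}
|\pair{\lambda}{x_L}|>\Big(\frac2r-1\Big)k(x_L)
\end{equation}
for every such $L$ with the following property: $\pi$ occurs in a representation induced from an essentially square integrable representation of $L$ with cuspidal support $(M,\xi)$.

For a generic $\pi$, the subgroups $L$ in question can be read off from the poles of Harish-Chandra's $\mu$-function. In general these poles determine the largest value of $r(\pi)$ among the discrete series with a given cuspidal support (Theorem \ref{thm:residual}). For $\textup{Sp}(2n)$ and $\textup{SO}(2n+1)$ we obtain a closed formula for every $r(\pi)$ in terms of the enhanced Langlands parameter (Theorem \ref{thm:classical}). For unipotent representations we obtain a formula in terms of a variety of Langlands parameters (Theorem \ref{thm:unip}).

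The main ingredient is a duality between decay and growth. If a discrete series representation decays faster than another representation grows, then Schur's orthogonality relations split it off from that representation. On the other hand, nothing can be split off from all infinitesimal deformations of an induced representation, because the Bernstein center moves along them. It follows that the H\"older conjugate of $r(\pi)$ is the smallest integrability exponent of an irreducible representation that has a nontrivial extension with $\pi$ (Theorem \ref{thm:duality}). The second ingredient is the description of the discrete spectrum by residual points, due to Opdam \cite{Opd1} for affine Hecke algebras and to Heiermann \cite{Hei} for $p$-adic groups.

The discrete series of $G$ is usually infinite, and Casselman's criterion by itself does not keep $r(\pi)$ away from $2$. However, when the Plancherel density is a product of $\gamma$-factors, its poles cannot come close to the unitary axis. For split almost simple $G$ with Coxeter number $h$ this gives
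\[
r(\pi)\le 2-\frac{2}{h}
\]
for all the representations mentioned above. Equality occurs in every type other than $A_n$ with $n\ge 2$.

\section{The integrability problem}
\subsection{Notation}
Let $q$ be the cardinality of the residue field of $F$. Fix a maximal split torus $A_0$ and a minimal parabolic subgroup $P_0=M_0N_0$ with $M_0=Z_G(A_0)$. Levi subgroups are taken to contain $M_0$. A Levi subgroup $L$ has a split center $A_L$, real vector spaces $\af_L\subset\af_0$ and $\af_L^*\subset\af_0^*$, and a map $H_L:L\to\af_L$ with $|\chi(l)|=q^{-\pair{\chi}{H_L(l)}}$ for all rational characters $\chi$. We put $\tau_\nu=\tau\otimes q^{-\pair{\nu}{H_L}}$. For $P=LN$ we write the modular character as $\delta_P=q^{-2\pair{\rho_P}{H_L}}$, and we abbreviate $\delta_0=\delta_{P_0}$ and $\rho_0=\rho_{P_0}$.

Representations are smooth and complex. Parabolic induction $i_P^G$ and the Jacquet functor $V\mapsto V_P$ are normalised. We write $i^L(\xi)$ for a representation of $L$ induced from $\xi$ when only its subquotients matter. A discrete series representation $\tau$ of $L$ has a unitary central character by convention, and its twists $\tau_\nu$ are called \emph{essentially discrete}.

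Let $\alpha_1,\dots,\alpha_n$ be the simple roots of $A_0$, and let $x_1,\dots,x_n\in\af_0$ be the dual basis. Let $P_i=L_iN_i$ be the standard maximal parabolic subgroup with $\af_{L_i}=\Rb x_i$. For $x\in\af_0$ and $\nu\in\af_0^*$ we put
\begin{equation}
k(x)=\frac12\sum_{\alpha>0}\dim(\mathfrak{g}_\alpha)\,|\pair{\alpha}{x}|,\qquad
\Vert\nu\Vert=\max_{x\neq0}\frac{|\pair{\nu}{x}|}{k(x)}.
\end{equation}
These norms are invariant under the Weyl group, and $k(x)=\pair{\rho_0}{x}$ for dominant $x$. Hence $\Vert\nu\Vert=\max_i\pair{\nu}{x_i}/\pair{\rho_0}{x_i}$ for dominant $\nu$. In particular:
\begin{enumerate}
\item[(1)] If $\nu'\le\nu$ in the dominance order and both are dominant, then $\Vert\nu'\Vert\le\Vert\nu\Vert$.
\item[(2)] $\Vert\rho_P\Vert=1$ for every proper parabolic subgroup $P$.
\item[(3)] If $L$ is maximal, $\af_L=\Rb x_L$ and $\nu\in\af_L^*$, then $\Vert\nu\Vert=|\pair{\nu}{x_L}|/k(x_L)$.
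\end{enumerate}

We use the Langlands classification in the following form (\cite[XI.2]{BW}, \cite{Ko}). An irreducible representation $\omega$ is the unique irreducible quotient of a standard module $i_P^G(\tau_\nu)$, where $P=LN$ is standard, $\tau$ is irreducible and tempered, and $\nu\in\af_L^*$ is strictly positive for $P$. We write $\nu(\omega)=\nu$. The quotient occurs once in the standard module, and every other irreducible subquotient $\omega'$ satisfies $\nu(\omega')<\nu(\omega)$ in the dominance order.

\subsection{Exponents and decay}
\begin{definition}
Let $V$ be a representation of $G$ of finite length. Let $\kappa(V)$ be the smallest real number $t$ such that, for some $i$, an exponent of $A_{L_i}$ on $V_{P_i}$ has real part $t\rho_{P_i}$. We put $\kappa(V)=\infty$ if all $V_{P_i}$ vanish.
\end{definition}
The Jacquet functors are exact, so $\kappa(V)$ is the minimum of $\kappa$ over the irreducible subquotients of $V$. By Casselman's criteria \cite[III.1--2]{Wal}, an irreducible $\pi$ is tempered iff $\kappa(\pi)\ge0$, and discrete iff $\kappa(\pi)>0$. It is supercuspidal iff $\kappa(\pi)=\infty$.

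The next lemma is Casselman's argument with $2$ replaced by $r$ (see also \cite{Si2}). Fix a special maximal compact subgroup $K_0$ in good position with respect to $A_0$, and put $D(g)=\vol(K_0gK_0)$. Since $G$ is unimodular, $D(g^{-1})=D(g)$.

\begin{lemma}\label{lem:cas}
Let $V$ be of finite length.
\begin{enumerate}
\item[(a)] If $t<\kappa(V)$, then every matrix coefficient of $V$ is $O(D^{-(1+t)/2})$. Moreover $D^{-1-\eta}$ is integrable for every $\eta>0$.
\item[(b)] For $0<r<\infty$, the representation $V$ is $L^r$ if and only if $\kappa(V)>2/r-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $a_i\in A_{L_i}$ such that $H_{L_i}(a_i)$ is a positive multiple of $x_i$. Put $a^m=\prod a_i^{m_i}$ for $m\in\Zb_{\ge0}^n$. By the Cartan decomposition there is a compact open set $\Gamma$ such that the sets $\Gamma a^m\Gamma$ cover $G$. Up to constants independent of $m$, both the volume of $\Gamma a^m\Gamma$ and the values of $D$ on it equal $\delta_0(a^m)^{-1}$. As $\delta_0(a_i)<1$, this gives the second assertion of (a).

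Let $K$ be a compact open subgroup with an Iwahori factorisation for all standard parabolic subgroups, and let $e_K$ be the projection onto $V^K$. The operators $T_i=e_Ka_ie_K$ on $V^K$ commute, and $\prod T_i^{m_i}=e_Ka^me_K$. The nonzero eigenvalues of $T_i$ are those of $\delta_0(a_i)^{1/2}a_i$ on $(V_{P_i})^{K\cap L_i}$ \cite[\S4.1]{Cas}. So the spectral radius of $T_i$ is at most $\delta_0(a_i)^{(1+\kappa(V))/2}$. If $K$ is small, then on $\Gamma a^m\Gamma$ a given matrix coefficient takes only values $\pair{\prod T_i^{m_i}v}{\tilde v}$, with $v,\tilde v$ in fixed finite sets of $K$-invariant vectors. This proves (a), and the ``if'' part of (b) follows.

Suppose that $\kappa(V)<\infty$. For small $K$, some $T_i$ has an eigenvalue $z$ with $|z|=\delta_0(a_i)^{(1+\kappa(V))/2}$. An eigenvector gives a matrix coefficient with value $z^m$ on $Ka_i^mK$. These double cosets are disjoint, of volume $\delta_0(a_i)^{-m}\vol(K)$. So the coefficient is not in $L^r$ if $r(1+\kappa(V))\le2$.
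\end{proof}

Thus, for a discrete series representation $\pi$ that is not supercuspidal,
\begin{equation}\label{eq:rkappa}
r(\pi)=\frac{2}{1+\kappa(\pi)},
\end{equation}
and $\pi$ is $L^r$ exactly for $r>r(\pi)$. From now on we work with $\kappa$.

\begin{lemma}\label{lem:ind}
If $P=LN$, $\tau$ is an irreducible tempered representation of $L$, and $\nu\in\af_L^*$, then $\kappa(i_P^G(\tau_\nu))\ge-\Vert\nu\Vert$.
\end{lemma}
\begin{proof}
By the geometric lemma, the real parts of the exponents of $i_P^G(\tau_\nu)_{P_i}$ are obtained from those of $i_P^G(\tau)_{P_i}$ by adding restrictions of Weyl conjugates $w\nu$. The latter exponents are nonnegative on $x_i$, since $i_P^G(\tau)$ is tempered. Finally $\pair{w\nu}{x_i}\ge-\Vert\nu\Vert k(x_i)$, and $k(x_i)=\pair{\rho_{P_i}}{x_i}$.
\end{proof}

\subsection{Known results and further comments}\label{Sect:known}
For $p$-adic groups the following is known.
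\begin{enumerate}
\item[(a)] Supercuspidal representations are $L^r$ for all $r>0$. The Steinberg representation is $L^r$ exactly for $r>1$, as its Iwahori-spherical matrix coefficient shows (cf.\ \cite{Bo}).
\item[(b)] A discrete series representation that is not supercuspidal is not $L^1$ \cite{Si1}. Equivalently, $\kappa(\pi)\le1$.
\item[(c)] Each discrete series representation is $L^r$ for some $r<2$, by Lemma \ref{lem:cas}.
\item[(d)] Discrete series representations are projective in the category of tempered representations (\cite[III.7]{Wal}, \cite{Me}).
\end{enumerate}
Theorem \ref{thm:duality} is the sharp quantitative form of (d). The principle behind it is familiar from $L^r$ harmonic analysis on $\textup{SL}_2(\Rb)$, where the discrete series that fail to be $L^r$ reappear in the principal series within a strip whose width depends on $r$ (see \cite{Ba}).

\section{Extensions of discrete series representations}
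In this section $\pi$ is a discrete series representation of $G$. Extensions are taken in the category of smooth representations.

\subsection{Splitting off a discrete series representation}
\begin{lemma}\label{lem:proj}
If $\pi'$ is irreducible and $\kappa(\pi)+\kappa(\pi')>0$, then $\Ext^1(\pi,\pi')=0$.
\end{lemma}
\begin{proof}
Let $0\to\pi'\to V\xrightarrow{\,f\,}\pi\to0$ be exact. Since $\kappa(V)=\min(\kappa(\pi),\kappa(\pi'))$ and $\kappa(\pi)>0$, we have $\kappa(\pi)+\kappa(V)>0$. Choose $w\in V$ and $\tilde v\in\pi^\vee$ with $\pair{f(w)}{\tilde v}=1$. For $v\in\pi$ define a linear form $S(v)$ on $V^\vee$ by
\[
\pair{S(v)}{\tilde w}=\textup{fdeg}(\pi)\int_G\pair{\pi(g^{-1})v}{\tilde v}\,\pair{gw}{\tilde w}\,dg .
\]
By Lemma \ref{lem:cas}(a) the integrand is $O(D^{-1-\eta})$ for some $\eta>0$, so the integral converges absolutely. A change of variables shows that $S$ is $G$-equivariant. Therefore $S(v)$ is smooth, and it lies in $V$ because $V$ is admissible. Schur's orthogonality relations give $f(S(v))=\pair{f(w)}{\tilde v}v=v$.
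\end{proof}

\subsection{Infinitesimal deformations}
\begin{lemma}\label{lem:jet}
Let $P=LN$ be a proper parabolic subgroup and let $\omega$ be an irreducible representation of $L$. If $\pi$ is a subquotient of $i_P^G(\omega)$, then $\Ext^1(\pi,\pi')\neq0$ for some irreducible subquotient $\pi'$ of $i_P^G(\omega)$.
\end{lemma}
\begin{proof}
Suppose not. Then $\Hom_G(\pi,-)$ is exact on the representations of finite length whose irreducible subquotients occur in $V_1:=i_P^G(\omega)$. In particular $\Hom_G(\pi,V_1)\ne0$.

Fix $0\ne\eta\in\af_L^*$. The cuspidal support of $i_P^G(\omega_{s\eta})$ is not constant in $s\in\Cb$. So there is an element $z$ of the Bernstein center \cite{BD} that acts on $i_P^G(\omega_{s\eta})$ by a nonconstant entire function $z(s)$. Subtracting a constant, we may assume that $z(0)=0$. Then $z$ kills $\pi$. Let $j\ge1$ be the order of vanishing of $z(s)$ at $0$.

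Put $R=\Cb[u]/(u^{j+1})$, and let $V=i_P^G(\omega\otimes q^{-u\pair{\eta}{H_L}})$, where we induce from a character with values in $R^\times$. In the compact picture, $V$ is the reduction modulo $s^{j+1}$ of the holomorphic family $i_P^G(\omega_{s\eta})$. Hence $z$ acts on $V$ by $cu^j$ with $c\neq0$. Moreover $V$ is filtered by copies of $V_1$, and $u^j$ maps $V$ onto $u^jV\simeq V_1$. By exactness there is a $\phi\in\Hom_G(\pi,V)$ with $u^j\phi\ne0$. But $cu^j\phi=z\circ\phi=\phi\circ z=0$, a contradiction.
\end{proof}

\subsection{The duality between decay and growth}
\begin{lemma}\label{lem:embed}
Suppose that $\kappa:=\kappa(\pi)$ is finite. Then $\pi$ embeds in $i_P^G(\tau_{\kappa\rho_P})$ for some standard maximal parabolic subgroup $P=LN$ and some discrete series representation $\tau$ of $L$.
\end{lemma}
\begin{proof}
Choose $P=P_i$ such that $\pi_P$ has an exponent with real part $\kappa\rho_P$. The corresponding generalised eigenspace of $A_L$ is a direct summand of $\pi_P$. It has an irreducible quotient $\tau_{\kappa\rho_P}$, where $\tau$ has a unitary central character. Frobenius reciprocity gives the embedding.

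Let $Q\subsetneq P$ be standard, and let $\lambda$ be the real part of an exponent of $\tau_{Q\cap L}$. Then $\lambda$ vanishes on $x_i$, and $\lambda+\kappa\rho_P$ is the real part of an exponent of $\pi_Q$. Let $j\ne i$ be such that $Q\subset P_j$. The restriction of this exponent to $A_{L_j}$ is an exponent of $\pi_{P_j}$. By the definition of $\kappa$,
\[
\pair{\lambda}{x_j}\ge\kappa\pair{\rho_Q-\rho_P}{x_j}>0 .
\]
This is Casselman's criterion for $\tau$ to be square integrable modulo the center.
\end{proof}

\begin{thm}\label{thm:duality}
Let $\pi$ be a discrete series representation of $G$ that is not supercuspidal. Then each of the following extrema is attained, and equals $\kappa(\pi)$:
\begin{enumerate}
\item[(a)] The minimum of $-\kappa(\pi')$ over the irreducible $\pi'$ with $\Ext^1(\pi,\pi')\neq0$.
\item[(b)] The minimum of the $t>0$ such that $\pi$ embeds in $i_P^G(\tau_{t\rho_P})$, with $P=LN$ maximal and $\tau$ in the discrete series of $L$.
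\item[(c)] The minimum of $\Vert\nu\Vert$ over the representations $i_P^G(\tau_\nu)$ that have $\pi$ as a subquotient, with $P=LN$ proper, $\tau$ irreducible and tempered, and $\nu\in\af_L^*$.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma \ref{lem:proj}, every number in (a) is at least $\kappa(\pi)$. Let $i_P^G(\tau_\nu)$ be as in (c), and let $\pi'$ be the subquotient provided by Lemma \ref{lem:jet}. With Lemma \ref{lem:ind} we obtain
\begin{equation}\label{eq:chain}
\kappa(\pi)\le-\kappa(\pi')\le\Vert\nu\Vert .
\end{equation}
So the numbers in (c) are at least $\kappa(\pi)$. They include those in (b), since $\Vert t\rho_P\Vert=t$. Lemma \ref{lem:embed} shows that the value $\kappa(\pi)$ occurs in (b). For that choice equality holds throughout \eqref{eq:chain}, so the value also occurs in (a).
\end{proof}

\begin{rem}
For $\pi'$ realising the minimum in (a), Lemma \ref{lem:cas} gives $1/r(\pi)+1/r(\pi')=1$. Here $r(\pi')=\infty$ if $\kappa(\pi)=1$. The basic example is the Steinberg representation together with the trivial representation in rank one.
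\end{rem}

\section{Residual points and the Plancherel density}
\subsection{Poles of the $\mu$-function}
Let $L\subset H$ be Levi subgroups, let $P=LN$ be a parabolic subgroup of $H$, and let $\tau$ be an irreducible representation of $L$. The standard intertwining operators satisfy
\begin{equation}\label{eq:mu}
J_{P|\bar P}(\tau_\nu)\,J_{\bar P|P}(\tau_\nu)=\mu^H(\tau_\nu)^{-1},
\end{equation}
where $\mu^H$ is Harish-Chandra's $\mu$-function, up to a positive constant. If $\tau$ is in the discrete series, then $\mu^H(\tau_\nu)$ is regular for imaginary $\nu$, and there it is the Plancherel density up to a constant \cite[IV.3, V.2, VIII]{Wal}.

Fix an irreducible supercuspidal representation $\xi$ of a Levi subgroup $M$. For $L\supset M$, the function $\mu^L(\xi_\nu)$ is a product of rank one factors $\mu_\alpha$, one for each pair $\pm\alpha$ of reduced roots of $A_M$ in $L$. Each factor depends on $\nu$ only through $\pair{\nu}{\alpha^\vee}$. Let $o_L(\xi)$ be the sum of the orders of the poles of these factors at $\xi$, where zeros count negatively. We call $L$ \emph{residual for $\xi$} if
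\[
o_L(\xi)=\dim\af_M-\dim\af_L .
\]
This condition involves only the root system and the rank one $\mu$-functions of $\xi$.

\begin{thm}[Heiermann, {\cite[Corollaire 8.7]{Hei}}]\label{thm:Hei}
The representation $i^L(\xi)$ has an essentially discrete subquotient if and only if $L$ is residual for $\xi$.
\end{thm}

If $M\subset L\subset H$ and $\omega$ is an irreducible subquotient of $i^L(\xi)$, then $\mu^H(\omega_\nu)$ is, up to a constant, the product of the $\mu_\alpha(\xi_\nu)$ over the roots that belong to $H$ but not to $L$ \cite[IV.3]{Wal}. Hence, for $\eta\in\af_L^*$ outside finitely many hyperplanes,
\begin{equation}\label{eq:order}
s\mapsto\mu^H(\omega_{s\eta})\ \text{ has a pole of order }\ o_H(\xi)-o_L(\xi)\ \text{ at } s=0 .
\end{equation}

\begin{lemma}\label{lem:red}
Let $H\supset M$ be residual for $\xi$. Let $\omega$ be an irreducible subquotient of $i^H(\xi)$ that is not essentially discrete, and let $i_P^H(\tau_\nu)$ be its standard module, with $P=LN$. Then:
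\begin{enumerate}
\item[(a)] $L\ne H$, and $\mu^H(\tau_{\nu+s\eta})$ has a pole at $s=0$ for generic $\eta\in\af_L^*$.
\item[(b)] The standard module is reducible.
\end{enumerate}
\end{lemma}
\begin{proof}
The tempered representation $\tau$ is a summand of $i^L(\delta)$ for a discrete series representation $\delta$ of some $L'\subset L$. By our assumption on $\omega$ we have $L'\ne H$. After conjugating these data in $H$, we may assume that $M\subset L'$ and that $\delta_\nu$ is a subquotient of $i^{L'}(\xi)$. Then $L'$ is residual for $\xi$ by Theorem \ref{thm:Hei}. The function $\mu^L$ is regular at $\delta$, and is unchanged when we twist by $\nu\in\af_L^*$. So \eqref{eq:order} gives
\[
o_L(\xi)\le o_{L'}(\xi)=\dim\af_M-\dim\af_{L'}<\dim\af_M-\dim\af_H=o_H(\xi).
\]
Thus $L\neq H$, and a second application of \eqref{eq:order} proves (a).

The argument for (b) is the usual one. The operator $J_{\bar P|P}(\tau_{\nu+s\eta})$ is holomorphic and nonzero at $s=0$. If the standard module were irreducible, this operator would be injective at $s=0$. It would then be bijective on the invariants of each compact open subgroup, since the two spaces have the same finite dimension. By (a) and \eqref{eq:mu}, $J_{P|\bar P}(\tau_{\nu+s\eta})$ would vanish at $s=0$. But a standard intertwining operator does not vanish at any point, as one sees by applying it to functions supported in the open cell \cite[IV.1]{Wal}.
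\end{proof}

\subsection{The exponent of a cuspidal support}
Suppose that $M\ne G$ and that $G$ is residual for $\xi$. Let $\lambda\in\af_M^*$ be such that $\xi_{-\lambda}$ is unitary. For a maximal Levi subgroup $L\supset M$ put
\[
t_L(\xi)=\frac{|\pair{\lambda}{x_L}|}{k(x_L)} .
\]
If $\tau_\nu$ is a subquotient of $i^L(\xi)$, with $\nu$ real and $\tau$ of unitary central character, then $\nu$ is the restriction of $\lambda$ to $\af_L$. Hence $\Vert\nu\Vert=t_L(\xi)$.

\begin{definition}
Let $\kappa(M,\xi)$ be the minimum of $t_L(\xi)$ over the maximal Levi subgroups $L\supset M$ that are residual for $\xi$.
\end{definition}

\begin{thm}\label{thm:residual}
\begin{enumerate}
\item[(a)] The minimum of $\kappa(\pi)$ over the discrete series representations $\pi$ with cuspidal support $(M,\xi)$ equals $\kappa(M,\xi)$.
\item[(b)] If $G$ is quasi-split, then every generic irreducible representation $\pi$ with cuspidal support $(M,\xi)$ is in the discrete series and satisfies $\kappa(\pi)=\kappa(M,\xi)$.
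\end{enumerate}
\end{thm}
\begin{proof}
(a) Let $\pi$ be a discrete series representation with this cuspidal support, and take the embedding of Lemma \ref{lem:embed}. After conjugating, we may assume that $M\subset L$ and that $\tau_{\kappa(\pi)\rho_P}$ is a subquotient of $i^L(\xi)$. Then $L$ is residual and $t_L(\xi)=\kappa(\pi)$. So the set of subgroups defining $\kappa(M,\xi)$ is not empty, and $\kappa(\pi)\ge\kappa(M,\xi)$.

Conversely, let $\mathcal N$ be the finite set of irreducible subquotients $\omega$ of $i^G(\xi)$ that are not discrete and satisfy $\Vert\nu(\omega)\Vert\le\kappa(M,\xi)$. We claim that $\mathcal N$ is not empty. Let $L$ realise the minimum $\kappa(M,\xi)$, and let $\tau_\nu$ be an essentially discrete subquotient of $i^L(\xi)$. If $\nu$ were $0$, the subquotients of $i^G(\tau)$ would be tempered. By Theorem \ref{thm:duality}(c) they would not be discrete, which contradicts Lemma \ref{lem:red}(a). So $\nu\neq0$, and the Langlands quotient attached to $\tau_\nu$ belongs to $\mathcal N$.

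Choose $\omega\in\mathcal N$ with $\nu(\omega)$ minimal in the dominance order. By Lemma \ref{lem:red}, its standard module is properly induced and reducible. Let $\pi$ be an irreducible subquotient of it other than $\omega$. Then $\nu(\pi)<\nu(\omega)$, so $\Vert\nu(\pi)\Vert\le\kappa(M,\xi)$, and $\pi\notin\mathcal N$ by minimality. Hence $\pi$ is discrete. Theorem \ref{thm:duality}(c) gives $\kappa(\pi)\le\Vert\nu(\omega)\Vert\le\kappa(M,\xi)$.

(b) The standard module of a generic irreducible representation is irreducible (\cite{HM}, \cite[Corollary 1.2]{HO}). By Lemma \ref{lem:red}(b), if $H$ is residual for $\xi$, then every generic irreducible subquotient of $i^H(\xi)$ is essentially discrete. Taking $H=G$ shows that $\pi$ is discrete.

Let $L$ realise the minimum $\kappa(M,\xi)$. Then $\pi$ is a subquotient of $i^G(\omega)$ for some irreducible subquotient $\omega$ of $i^L(\xi)$. By Rodier's theorem \cite{Ro}, $\omega$ is generic, so it is essentially discrete. Theorem \ref{thm:duality}(c) gives $\kappa(\pi)\le t_L(\xi)=\kappa(M,\xi)$, and (a) gives the reverse inequality.
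\end{proof}

\section{Langlands parameters and integrability. Main result.}
\subsection{Classical groups}
We begin with a case that can be read off directly from the definition of $\kappa$.
\begin{ex}
Let $\pi$ be a discrete series representation of $\textup{PGL}_{ad}(F)$ attached to a segment of length $a\ge2$ of supercuspidal representations of $\textup{GL}_d(F)$. Its nonzero maximal Jacquet modules have type $(jd,(a-j)d)$, with exponent $(\frac{a-j}2,-\frac j2)=\rho_P/d$ \cite{Ze}. Thus $\kappa(\pi)=1/d$ and $r(\pi)=2d/(d+1)$.
\end{ex}

Now let $G$ be $\textup{Sp}(2n)$ or the split group $\textup{SO}(2n+1)$, and put $N=2n+1$ or $N=2n$ respectively. By \cite{Ar}, a discrete series representation $\pi$ is determined by a parameter
\[
\varphi=\bigoplus_{(\sigma,a)\in\Jord(\pi)}\sigma\otimes\textup{Sym}^{a-1}(\Cb^2)
\]
of dimension $N$, and a function $\varepsilon:\Jord(\pi)\to\{\pm1\}$ with product $1$. We use the normalisation of \cite[\S3]{Xu}. The summands are distinct, and they are orthogonal for $\textup{Sp}(2n)$ and symplectic for $\textup{SO}(2n+1)$. We identify $\sigma$ with a unitary supercuspidal representation of $\textup{GL}_{d_\sigma}(F)$. For fixed $\sigma$, the integers $a$ all have the same parity.

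For $(\sigma,a)\in\Jord(\pi)$, let $a_-$ be the largest integer less than $a$ with $(\sigma,a_-)\in\Jord(\pi)$. If there is none, put $a_-=0$ for even $a$ and $a_-=-1$ for odd $a$. We set $\varepsilon(\sigma,0)=1$. Call $(\sigma,a)$ \emph{linked} if $a_-\ge0$ and $\varepsilon(\sigma,a)=\varepsilon(\sigma,a_-)$, and put
\[
a^*=\begin{cases}a_-&\text{if $(\sigma,a)$ is linked,}\\-a_--2&\text{otherwise.}\end{cases}
\]

For $a+b\in2\Zb_{>0}$, let $\delta(\sigma;a,b)$ be the unique irreducible subrepresentation of
\[
\sigma|\cdot|^{(a-1)/2}\times\sigma|\cdot|^{(a-3)/2}\times\dots\times\sigma|\cdot|^{-(b-1)/2}.
\]
Every essentially discrete representation of a general linear group has this form, with $\sigma$ unitary and $a,b$ real \cite{Ze}. We need three facts from the classification of M{\oe}glin and Tadi\'c (\cite{Moe}, \cite[\S2]{MT}; see \cite{Xu} for proofs in terms of Arthur's parameters).
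\begin{enumerate}
\item[(J1)] If $\pi\hookrightarrow\delta(\sigma;a,b)\rtimes\tau$ with $\tau$ in the discrete series, then $(\sigma,a)\in\Jord(\pi)$. If $b>0$, then also $(\sigma,b)\in\Jord(\pi)$.
\item[(J2)] A block $(\sigma,a)$ with $a_-\ge0$ is linked iff $\pi\hookrightarrow\delta(\sigma;a,-a_-)\rtimes\pi'$ for some $\pi'$.
\item[(J3)] If $(\sigma,a)\in\Jord(\pi)$ and $a+a^*>0$, then $\pi\hookrightarrow\delta(\sigma;a,a^*)\rtimes\pi'$ for some irreducible $\pi'$.
\end{enumerate}

\begin{thm}\label{thm:classical}
For every discrete series representation $\pi$ of $\textup{Sp}(2n)$ or split $\textup{SO}(2n+1)$,
\begin{equation}\label{eq:classical}
\kappa(\pi)=\min\Big\{\frac{a-a^*}{2N-d_\sigma(a+a^*)}\ \Big|\ (\sigma,a)\in\Jord(\pi),\ a+a^*>0\Big\},
\end{equation}
where the minimum of the empty set is $\infty$.
\end{thm}
\begin{proof}
The representation $\delta(\sigma;a,b)$ is the twist by $|\det|^{(a-b)/4}$ of a discrete series representation of $\textup{GL}_m(F)$, where $m=d_\sigma(a+b)/2$. The corresponding maximal parabolic subgroup has $\delta_P=|\det|^{N-m}$. So the real part of the exponent is $t_\sigma(a,b)\rho_P$, with
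\[
t_\sigma(a,b)=\frac{a-b}{2N-d_\sigma(a+b)} .
\]
By (J3) and Frobenius reciprocity, $\kappa(\pi)$ is at most the right hand side of \eqref{eq:classical}.

Conversely, assume that $\kappa(\pi)<\infty$. By Lemma \ref{lem:embed}, $\pi\hookrightarrow\delta(\sigma;a,b)\rtimes\tau$ with $\tau$ discrete and $t_\sigma(a,b)=\kappa(\pi)>0$. Thus $b<a$, and (J1) gives $(\sigma,a)\in\Jord(\pi)$. We have $b\le a_-$, by (J1) if $b>0$ and by parity if $b\le0$.

We claim that $b\le a^*$. If the block is linked or $a_-=-1$, then $a^*=a_-$ and there is nothing more to prove. In the remaining case, suppose that $b\ge-a_-$. Then $\delta(\sigma;a,b)$ equals $\delta(\sigma;a,-a_-)$, or it embeds in a representation induced from $\delta(\sigma;a,-a_-)$ and a second segment. This contradicts (J2). Hence $b\le-a_--2=a^*$.

It follows that $a+a^*\ge a+b>0$. The derivative of $t_\sigma(a,b)$ with respect to $b$ has the sign of $d_\sigma a-N\le0$. The denominator stays positive for $b\le a^*$, since $d_\sigma(a+a^*)\le N$. Therefore $\kappa(\pi)=t_\sigma(a,b)\ge t_\sigma(a,a^*)$.
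\end{proof}

\begin{ex}
The set in \eqref{eq:classical} is empty exactly when the blocks have no gaps and the signs alternate, which is M{\oe}glin's criterion for supercuspidality \cite[Theorem 3.3]{Xu}. For the Steinberg representation there is one block, with $a=N$ and $d_\sigma=1$, and the formula gives $\kappa=1$. For $\textup{SO}(5)$ with blocks $(1,2)$ and $(\chi,2)$, where $\chi\ne1$ is quadratic and $\varepsilon=1$, it gives $\kappa=1/3$ and $r(\pi)=3/2$.
\end{ex}

\subsection{Unipotent representations}
Let $G$ be split and of adjoint type, with dual group $G^\vee$. We use Lusztig's classification of the unipotent representations \cite{Lu}, normalised as in \cite{So}, so that tempered representations have bounded parameters.

Fix a semisimple element $s\in G^\vee$, and put
\[
V_s=\{X\in\mathfrak{g}^\vee\mid\textup{Ad}(s)X=q^{-1}X\}.
\]
The finitely many orbits $C$ of $Z_{G^\vee}(s)$ on $V_s$ correspond to the unramified Langlands parameters $\varphi_C$ with infinitesimal parameter $s$. The irreducible unipotent representations $\pi(C,\Ec)$ with these parameters are indexed by the irreducible equivariant local systems $\Ec$ on $C$ on which the center of $G^\vee$ acts trivially. The element $\nu_C:=\nu(\pi(C,\Ec))$ depends only on $C$: it is the logarithm of the absolute value of $\varphi_C(\textup{Fr})$, suitably normalised. If $\nu_C=0$ then $C$ is the open orbit $O$. The discrete series representations are the $\pi(O,\Ec)$ for which the stabilisers of the points of $O$ are finite.

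We use the $p$-adic Kazhdan--Lusztig formula, in the form proved in \cite[Theorems D and E]{So}. It states that the multiplicity of $\pi(C',\Ec')$ in the standard module of $\pi(C,\Ec)$ is the multiplicity of $\Ec$ in $\bigoplus_i\mathcal{H}^i(\IC(C',\Ec'))|_C$.

\begin{thm}\label{thm:unip}
Let $\pi=\pi(O,\Ec)$ be a unipotent discrete series representation that is not supercuspidal. Then
\[
\kappa(\pi)=\min\{\Vert\nu_C\Vert\mid C\neq O,\ \IC(O,\Ec)|_C\neq0\}.
\]
If $\Ec$ is trivial, this is the minimum of $\Vert\nu_C\Vert$ over the orbits $C$ of codimension one in $V_s$.
\end{thm}
\begin{proof}
By parts (b) and (c) of Theorem \ref{thm:duality}, $\kappa(\pi)$ is the minimum of $\Vert\nu\Vert$ over the non-tempered standard modules that contain $\pi$. These have the same cuspidal support as $\pi$, so they are the standard modules of certain $\pi(C,\Ec')$ with $C\ne O$. The center of $G^\vee$ acts trivially on the stalks of $\IC(O,\Ec)$. By the multiplicity formula, such an $\Ec'$ exists on $C$ exactly when $\IC(O,\Ec)|_C\ne0$. This proves the first assertion.

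If $\Ec$ is trivial, then $\IC(O,\Ec)$ is a shift of the constant sheaf on $V_s$, so every $C\ne O$ occurs. The orbit $O$ is the quotient of a reductive group by a finite subgroup, hence affine. Its complement is therefore of pure codimension one. So each $C\neq O$ lies in the closure of an orbit $C'$ of codimension one. The lowest cohomology sheaf of $\IC(C',1)$ contains the constant sheaf along $C$. Hence $\pi(C',1)$ occurs in the standard module of $\pi(C,1)$. This gives $\nu_{C'}\le\nu_C$, and so $\Vert\nu_{C'}\Vert\le\Vert\nu_C\Vert$.
\end{proof}

\subsection{Main Theorem}
Let $\pi$ have cuspidal support $(M,\xi)$. We say that a maximal Levi subgroup $L\supset M$ is \emph{attached to $\pi$} if $\pi$ is a subquotient of $i^G(\omega)$ for some essentially discrete subquotient $\omega$ of $i^L(\xi)$. Such an $L$ is residual for $\xi$.

\begin{thm}\label{thm:main}
Let $G$ be the group of points of a connected semisimple group over $F$. Let $\pi$ be a discrete series representation of $G$ with cuspidal support $(M,\xi)$, where $M\neq G$. Let $\lambda\in\af_M^*$ be such that $\xi_{-\lambda}$ is unitary, and let $0<r<\infty$.
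\begin{enumerate}
\item[(a)] The representation $\pi$ is $L^r$ if and only if the inequality \eqref{eq:crit} holds for every maximal Levi subgroup $L$ attached to $\pi$.
\item[(b)] All discrete series representations with cuspidal support $(M,\xi)$ are $L^r$ if and only if \eqref{eq:crit} holds for every maximal Levi subgroup $L\supset M$ that is residual for $\xi$. If $G$ is quasi-split and $\pi$ is generic, this holds if and only if $\pi$ itself is $L^r$.
\item[(c)] Let $G$ be split and almost simple, with Coxeter number $h$. Assume that $\xi$ is generic, or that $\pi$ is unipotent, or that $G$ is $\textup{Sp}(2n)$ or $\textup{SO}(2n+1)$. Then
\[
r(\pi)\le2-\frac2h .
\]
\item[(d)] If $G$ is split, almost simple, and not of type $A_n$ with $n\ge2$, then equality holds in (c) for some Iwahori-spherical discrete series representation.
\end{enumerate}
\end{thm}
\begin{proof}
(a) and (b): If $L$ is attached to $\pi$, then $\kappa(\pi)\le t_L(\xi)$ by Theorem \ref{thm:duality}(c). Equality holds for a conjugate of the subgroup $L$ of Lemma \ref{lem:embed}. So (a) follows from Lemma \ref{lem:cas}(b). In the same way, (b) follows from Theorem \ref{thm:residual}.

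(c) By \eqref{eq:rkappa} we must show that $\kappa(\pi)\ge1/(h-1)$. Let $\theta^\vee$ be the highest coroot, so that $\pair{\rho_0}{\theta^\vee}=h-1$.

Suppose first that $\xi$ is generic or that $\pi$ is unipotent. In the first case $i^G(\xi)$ has a generic subquotient, and by Theorem \ref{thm:residual} we may assume that $\pi$ is generic. By Lemma \ref{lem:embed}, $\pi\hookrightarrow i_P^G(\tau_{\kappa(\pi)\rho_P})$ with $P=LN$ maximal and $\tau$ discrete. Here $\tau$ is generic, respectively unipotent. Write $\kappa(\pi)\rho_P=s_0\varpi$, where $\varpi$ is the fundamental weight attached to $P$. By Lemma \ref{lem:red}(a), the function $\mu^G(\tau_{s\varpi})$ has a pole at $s=s_0>0$.

For $1\le j\le\pair{\varpi}{\theta^\vee}$, let $R_j$ be the representation of $L^\vee$ on the span of the root spaces in $\mathfrak{g}^\vee$ of the coroots $\alpha^\vee$ with $\pair{\varpi}{\alpha^\vee}=j$. Up to a factor without zeros or poles,
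\begin{equation}\label{eq:Langlands}
\mu^G(\tau_{s\varpi})=\prod_j\frac{L(1-js,\tau,R_j^\vee)\,L(1+js,\tau,R_j)}{L(js,\tau,R_j)\,L(-js,\tau,R_j^\vee)} .
\end{equation}
The $L$-functions are reciprocals of polynomials in $q^{-s}$, and they have no poles at positive real arguments. For generic $\tau$, the formula is \cite[Corollary 3.6]{Sha} and the holomorphy is \cite[Theorem 1.1]{HO}. For unipotent $\tau$, the Plancherel density is, up to a constant, the absolute value of the adjoint $\gamma$-factor of a bounded parameter \cite[Theorem 4.5.1]{Opd2}. This is \eqref{eq:Langlands} for imaginary $s$, with the Artin $L$-functions of that parameter, and the identity extends to all $s$ by rationality.

The pole at $s_0$ must therefore come from a factor $L(1-js,\tau,R_j^\vee)$. So $js_0\ge1$ for some $j$, and
\[
1\le s_0\pair{\varpi}{\theta^\vee}=\kappa(\pi)\pair{\rho_P}{\theta^\vee}\le\kappa(\pi)(h-1).
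\]
The last step holds because $\rho_0-\rho_P$ is a nonnegative combination of positive roots and $\theta^\vee$ is dominant.

For the classical groups we use \eqref{eq:classical}. There $a-a^*$ and $a+a^*$ are positive even integers. For $\textup{SO}(2n+1)$ we have $h=N$, and each term is at least $2/(2N-2)=1/(h-1)$. For $\textup{Sp}(2n)$ we have $h=N-1$ and $N\ge3$. If $a-a^*\ge4$, the term is at least $4/(2N-2)\ge1/(N-2)$. If $a-a^*=2$, then $a+a^*=2a-2$. So $d_\sigma(a+a^*)\ge4$ unless $d_\sigma=1$ and $a=2$, and such a block is not orthogonal. The term is then at least $2/(2N-4)=1/(h-1)$.

(d) Let $\theta$ be the root whose coroot is $\theta^\vee$. Under our assumption on the type, the roots $\alpha$ with $\pair{\theta}{\alpha^\vee}=0$ are those of a standard maximal Levi subgroup $L$, and we may take $x_L=\theta^\vee$. Every other positive root $\alpha\ne\theta$ has $\pair{\theta}{\alpha^\vee}=1$. Let $\rho^L$ be the half sum of the positive roots of $L$. Define an unramified character of $A_0$ by
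\[
\xi(a)=(-1)^{\textup{val}\,\theta(a)}\,q^{-\pair{\lambda}{H_{A_0}(a)}},\qquad\lambda=\rho^L+\theta/2 .
\]
For a split group, $\mu_\alpha$ has a simple pole at $\xi$ if $\xi\circ\alpha^\vee=|\cdot|^{\pm1}$. It has a double zero if $\xi\circ\alpha^\vee=1$, and otherwise it is regular and nonzero.

If $\pair{\theta}{\alpha^\vee}=1$, then $\xi\circ\alpha^\vee$ is negative on a uniformiser, so $\alpha$ contributes nothing. If $\alpha$ is a positive root of $L$, then $\xi\circ\alpha^\vee$ is $|\cdot|$ raised to the height of $\alpha^\vee$. So exactly the simple roots of $L$ contribute, each with a simple pole. Finally $\xi\circ\theta^\vee=|\cdot|$. Thus both $L$ and $G$ are residual for $\xi$, and
\[
t_L(\xi)=\frac{\pair{\lambda}{\theta^\vee}}{\pair{\rho_0}{\theta^\vee}}=\frac1{h-1}.
\]
By Theorem \ref{thm:residual}(a), some discrete series subquotient $\pi$ of $i^G(\xi)$ has $\kappa(\pi)\le1/(h-1)$. It is Iwahori-spherical, and (c) gives equality.
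\end{proof}

\begin{rem}
Parts (a) and (b) hold without any hypothesis on $G$ or on the residue characteristic. We have not proved (c) for every discrete series representation of every split group. The proof shows that it holds whenever \eqref{eq:Langlands} does, with $L$-functions that have no poles at positive real arguments. So the general case would follow from Langlands' conjecture on the Plancherel measure (see \cite{Sha}).
\end{rem}

\end{document}
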